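\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GL}{\mathrm{GL}_2(\Z)}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\newcommand{\PGL}{\mathrm{PGL}_2(\Z)}

\title[Common and Cosmetic Dehn Fillings]{Common Fillings, Cosmetic Fillings,\\[5pt]
and the Decidability of Dehn Filling Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm that decides whether two compact orientable 3-manifolds with toral
boundary have a common Dehn filling. The manifolds may have any number of boundary
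components, and need not be hyperbolic or irreducible.

More generally, we decide every finite system of equations and inequations between Dehn
fillings, by reducing it to a system over $\GL$. Two further consequences are:
\begin{enumerate}
\item It is decidable whether a manifold has a pair of cosmetic fillings.
\item It is decidable whether a link in $S^3$ is determined by its complement.
\end{enumerate}
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

A \emph{Dehn filling equation} is a statement $X(\alpha)\cong Y(\beta)$, in which $X$ and $Y$
are given 3-manifolds with toral boundary and some of the filling slopes are unknown. Two basic
decision problems are of this kind. The \emph{common filling problem} asks whether some filling
of $X$ is homeomorphic to some filling of $Y$. The \emph{cosmetic filling problem} asks whether
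two inequivalent fillings of $X$ are homeomorphic. As far as we know, neither had been solved
for manifolds with more than one boundary torus, even hyperbolic ones. We solve both for all
manifolds. Our main result allows any finite system, in which unknowns may be repeated and cores
of the attached solid tori may be retained as a link (see Subsection~\ref{sub:notation} for the
definitions):

\begin{thm}
\label{thm:main}
There is an algorithm that decides whether a finite system of Dehn filling equations and
inequations has a solution, and finds a solution if there is one.
\end{thm}

\begin{rmk}
The homeomorphism problem for 3-manifolds is solvable (see \cite{kuperberg}), so a solution that
exists can be found by trying all slopes. The difficulty is to recognize that none exists.
\end{rmk}

Call multislopes $\alpha,\beta$ of $X$ a \emph{cosmetic pair} if $X(\alpha)$ and $X(\beta)$ are
homeomorphic and no homeomorphism of $X$ takes $\alpha$ to $\beta$. In either place one may or
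may not insist that orientation be preserved. With any of these conventions we obtain:

\begin{cor}
\label{cor:main}
Each of the following is decidable:
\begin{enumerate}
\item whether two given manifolds have a common Dehn filling;
\item whether a given manifold has a cosmetic pair of multislopes;
\item whether a given link in $S^3$ is determined by its complement;
\item given links $L\cup c$ and $L'\cup c'$ in $S^3$ with $c$ and $c'$ unknotted, whether $L$ and
$L'$ become isotopic after some numbers of twists along $c$ and $c'$.
\end{enumerate}
\end{cor}

For knots the answer to (3) is always yes, by Gordon and Luecke \cite{gordonluecke}. For links it
is often no; see \cite{gordon}.

Earlier algorithms either treat one boundary torus or keep one side of the equation fixed. For
one boundary torus, Jaco and Sedgwick \cite{jacosedgwick} decide whether some filling is
reducible, Haken, the 3-sphere or a lens space. Futer, Purcell and Schleimer \cite{fps,fps2}
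treat cosmetic and common fillings of one-cusped hyperbolic manifolds, making effective an
argument of Bleiler, Hodgson and Weeks \cite{bhw}. For any number of tori, the algorithm of
Matou\v{s}ek, Sedgwick, Tancer and Wagner \cite{mstw} decides whether some filling is $S^3$, and
Schmalian \cite{schmalian} decides whether some filling is a prescribed manifold. In the common
filling problem the manifold is not prescribed. With several cusps there are usually infinitely
many exceptional fillings on each side, and these infinite families have to be compared with one
another.

Theorem~\ref{thm:main} concerns existential statements. It does not settle:

\begin{que}
Is the full first-order theory of Dehn filling equations decidable?
\end{que}

\bigskip\noindent
We deduce Theorem~\ref{thm:main} from a description of the solutions of a single equation.
Represent a slope by a matrix in $\GL$ that has it as first column. A set of tuples of matrices is
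\emph{Diophantine} if it is existentially defined by equations in the group $\GL$, inequations
and rational constraints (Definition~\ref{dfn:dioph}).

\begin{thm}
\label{thm:definable}
The solution set of a Dehn filling equation is Diophantine, and so is its complement. Defining
formulas for both can be computed from the equation.
\end{thm}

The group $\GL$ is virtually free, so a form of Makanin's algorithm \cite{makanin} decides
whether a Diophantine set is empty. It is important that we use only the group law. Written in
matrix entries, the same conditions would be polynomial equations over $\Z$, for which there is
no general algorithm.

Section~\ref{sec:background} collects the topological results that we use. In
Section~\ref{sec:equations} we show that two relations on $\GL$, and their negations, are
Diophantine: equality up to Dehn twists, and conjugacy among elements that move $\infty$ a bounded
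distance in the Farey graph.

In Section~\ref{sec:tree} we build a finite tree that records how the two sides of an equation can
degenerate. Its vertices are \emph{templates}, that is, fixed collections of geometric pieces with
variable gluing matrices. Rieck and Yamashita \cite[Proposition~5.1]{rieckyamashita} associate a
tree of exceptional fillings to a manifold and prove it finite using the well-ordering of volumes;
we use their argument. The bound on monodromies in Proposition~\ref{prop:tree} is an effective
counterpart of their Theorem~6.1. Our tree also passes through Seifert pieces, where one edge
accounts for infinitely many slopes. The operations on Seifert pieces are those of Waldhausen
\cite{waldhausen} and Neumann \cite{neumann}.

In Section~\ref{sec:proof} we prove the results stated above, assuming two propositions that
compare prime summands. These are proved in Sections~\ref{sec:bundles} and~\ref{sec:others}.
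Finally, in Section~\ref{sec:converse} we show that every system of equations in $\PGL$ can be
written in terms of Dehn filling equations. Thus equations in the modular group are part of the
problem itself.

\section{Background}
\label{sec:background}

Manifolds are compact, connected, oriented and 3-dimensional, with boundary a possibly empty union
of tori. They are given by triangulations. Homeomorphisms preserve orientation unless we say
otherwise, and $-X$ is $X$ with the opposite orientation. \emph{Hyperbolic} means that the
interior has a complete hyperbolic metric of finite volume. We write $P$ for the pair of pants,
$K$ for the orientable twisted $I$-bundle over the Klein bottle, and $\Delta$ for the geometric
intersection number of slopes. We count $S^3$ and $S^2\times S^1$ as lens spaces.

\subsection{Notation}
\label{sub:notation}

\begin{enumerate}
\item The group $\Gamma=\GL$ acts on $\Q\cup\{\infty\}$ by fractional linear maps. Put
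\[
t=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
u=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
The stabilizer of $\infty$ is $B=\{\pm t^k,\ \pm t^k\sigma \mid k\in\Z\}$.

\item A \emph{framing} of a boundary torus is a positively oriented basis $(e_1,e_2)$ of its first
homology. The slope $\pm(pe_1+qe_2)$ is written $p/q$. A \emph{multislope} is a choice of slope on
every boundary torus. A gluing of two framed tori is given by a matrix of determinant $-1$.

\item A \emph{pair} is a closed manifold together with a possibly empty link, unordered and
unoriented. Connected sums of pairs are formed away from the links. The \emph{trivial} pair is
$(S^3,\emptyset)$, and a nontrivial pair is \emph{prime} if the exterior of its link is prime.

\item A \emph{term} in the slope variables $x_1,\dots,x_n$ consists of a framed manifold $X$, a
set of distinguished boundary tori, and for each boundary torus either a fixed slope or an
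expression $cx_i$ with $c\in\Gamma$. Its value is the pair formed by the filled manifold and the
cores of the solid tori attached to the distinguished tori. We write $X(\alpha)$ if no torus is
distinguished and $X[\alpha]$ if all are. The mirror image of a term is again a term.

\item A \emph{Dehn filling equation} is a statement $\tau_1\cong\tau_2$, and an \emph{inequation}
is a statement $\tau_1\not\cong\tau_2$, where $\tau_1$ and $\tau_2$ are terms.

\item We write $H(x,y)$ for $T^2\times[0,1]$ filled along the slopes $x$ and $y$ of $T^2$. The
conditions $x=y$ and $\Delta(x,y)=1$ are the equations $H(x,y)\cong S^2\times S^1$ and
$H(x,y)\cong S^3$.
\end{enumerate}

\subsection{Decompositions}

We use the following classical uniqueness theorems; see \cite{hatcher}, \cite[Chapter~1]{afw}
and \cite{jankinsneumann}.

\begin{thm}
\label{thm:unique}
\leavevmode
\begin{enumerate}
\item Two connected sums of prime pairs are homeomorphic if and only if their summands are
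homeomorphic after reordering.
\item Suppose that disjoint incompressible tori cut an irreducible manifold into hyperbolic and
Seifert pieces, that no piece is $T^2\times[0,1]$, and that no choice of Seifert fibrations
matches across any of the tori. Then these are the JSJ tori, and they are unique up to isotopy.
\item A Seifert manifold with nonempty boundary, other than a solid torus, $T^2\times[0,1]$ or
$K$, has one fibration up to isotopy. The manifold $K$ has two: one over the disk with two cone
points of order two, and one over the M\"obius band. The fiber of the second is the unique slope
of finite order in $H_1(K)$.
\item Homeomorphic closed Seifert manifolds are homeomorphic by a fiber-preserving map, except for
lens spaces, the flat circle bundle over the Klein bottle, and prism manifolds one of which is
fibered over the projective plane.
\item The torus bundles with monodromies $a,a'\in\SL$ are homeomorphic if and only if $a'$ is
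conjugate in $\SL$ to $a$ or to $\sigma a^{-1}\sigma$.
\end{enumerate}
\end{thm}

Part (1) is the Kneser--Milnor theorem for the link exteriors. Its proof changes sphere systems
only in the interior, so the homeomorphisms between summands agree with the original one on the
boundary tori and preserve meridians.

We frame a solid torus so that its meridian is $\infty$. We frame a circle bundle over a surface
$F$ with nonempty boundary so that the fiber is $\infty$ and the boundary of a section is $0$ on
each torus; if $F$ is orientable, we orient the fibers coherently. The following is standard
\cite{waldhausen,neumann}.

\begin{lem}
\label{lem:boundary}
The homeomorphisms of a solid torus induce exactly the matrices $\pm t^k$ on its boundary, and all
of these are realized preserving the core.

Given two circle bundles over homeomorphic surfaces with boundary, and any bijection between their
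boundary tori, the fiber-preserving homeomorphisms that realize the bijection induce exactly the
tuples $(\epsilon_it^{k_i})_i$ with $\epsilon_i=\pm1$ and $\sum k_i=0$, where the signs are
required to be equal if the base is orientable.
\end{lem}

The prime and JSJ decompositions of a manifold, and the Seifert and hyperbolic structures on its
pieces, can be computed. So can the finite set of isometries between two hyperbolic manifolds
\cite{jacotollefson,kuperberg}.

\subsection{Hyperbolic Dehn filling}

We need two results. The first is due to Gromov, J\o rgensen and Thurston; see
\cite[Chapter~6]{thurston} and \cite{soma}.

\begin{thm}
\label{thm:volume}
The set of volumes of hyperbolic manifolds is well ordered. If a cusp of a hyperbolic manifold $N$
is filled, then every hyperbolic JSJ piece of every prime summand of the result has smaller volume
than $N$.
\end{thm}

The second is the effective Dehn filling theorem of Hodgson and Kerckhoff \cite{hk} and Futer,
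Purcell and Schleimer \cite{fps}, in the following form.

\begin{thm}
\label{thm:long}
Let $N$ be a framed hyperbolic manifold, and let $\varepsilon>0$ be rational, with $2\varepsilon$
smaller than $0.1$ and than the length of every closed geodesic of $N$. One can compute a finite
set of slopes $\Sigma(N,\varepsilon)$ with the following property. If any collection of cusps of
$N$ is filled along slopes outside $\Sigma(N,\varepsilon)$, the result is hyperbolic, and up to
isotopy the cores are exactly its primitive closed geodesics of length less than $\varepsilon$.
\end{thm}

\begin{proof}
For any $\delta>0$ there is an explicit bound such that filling along slopes of larger normalized
length gives a hyperbolic manifold $N'$, in which the cores form a geodesic link of total length
less than $\delta$ (\cite{hk}, \cite[Section~6]{fps}). The finitely many slopes below the bound
are computed from the cusp shapes. By \cite[Theorem~1.2]{fps}, for an explicit
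$\delta<\varepsilon$ the natural inclusion takes the $2\varepsilon$-thick part of $N$ into the
$\varepsilon$-thick part of $N'$. By the choice of $\varepsilon$, the former is $N$ with its cusps
truncated. So a closed geodesic of $N'$ shorter than $\varepsilon$ lies in an attached solid
torus, and is a power of its core.
\end{proof}

\section{Equations in $\GL$}
\label{sec:equations}

In this section we set up the language in which sets of fillings will be described. Existential
formulas are not closed under negation. Since we want to solve inequations, we describe each
relation and its negation separately.

\subsection{Diophantine sets}

A subset of $\Gamma$ is \emph{rational} if it can be built from finite sets by taking unions,
products and generated submonoids. For example, $B$, its cosets, and the set
$\{g\mid g\infty\in s+\Z\}$ for a fixed $s\in\Q$ are rational.

\begin{dfn}
\label{dfn:dioph}
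A subset of $\Gamma^n$ is \emph{Diophantine} if it is a projection of a subset of some
$\Gamma^{n+m}$ defined by a finite Boolean combination of conditions $w\in R$, where $w$ is a word
in the variables, their inverses and constants, and $R$ is rational. A function is Diophantine if
its graph is.

A condition is \emph{definite on} $D\subset\Gamma^n$ if there are Diophantine sets $A^+$ and $A^-$
such that a point of $D$ lies in $A^+$ exactly when the condition holds, and in $A^-$ exactly when
it fails.
\end{dfn}

Taking $R=\{1\}$ gives equations and inequations. Whenever we say that something is Diophantine or
definite, we mean also that the defining formulas can be computed.

Diophantine sets are closed under finite unions, finite intersections and projections. Definite
conditions are closed under Boolean operations and under substitution of Diophantine functions. To
prove that a condition is definite we may therefore split into finitely many definite cases.

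\begin{thm}
\label{thm:makanin}
It is decidable whether a Diophantine set is empty.
\end{thm}

Indeed, in a virtually free group the rational subsets form an effective Boolean algebra, and
solvability of finite systems of equations, inequations and rational constraints is decidable.
This extension of Makanin's theorem is due to Lohrey and S\'enizergues \cite{lohreysenizergues}
and to Dahmani and Guirardel \cite{dahmaniguirardel}.

\subsection{Dehn twists}

We represent an integer $k$ by $t^k$. Linear equations with constant coefficients, congruences to
a fixed modulus, and positivity are then definite conditions on integers.

For $g\notin B$, let $\kappa(g)$ be the integer $k$ for which $g\infty\in(k,k+1]$. By Euclid's
algorithm,
\[
\{g\mid g\infty\in(0,1]\}=u\,\{t,u\}^*\,B,
\]
where $\{t,u\}^*$ is the monoid generated by $t$ and $u$. This set is rational, and $\kappa(g)=k$
exactly when it contains $t^{-k}g$. Hence $\kappa$ is a Diophantine function. It satisfies
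$\kappa(t^kgt^l)=k+\kappa(g)$.

\begin{lem}
\label{lem:twist}
Let $\Lambda$ be a subgroup of $\Z^{2n}$. The following condition on
$(g,g')\in\Gamma^n\times\Gamma^n$ is definite: there is $(k,l)\in\Lambda$ with
\[
g_e'=t^{k_e}g_et^{-l_e}\qquad(e=1,\dots,n).
\]
\end{lem}

\begin{proof}
Consider each $e$ separately. If exactly one of $g_e,g_e'$ lies in $B$, there is no solution.

If neither does, the only possible values are
\[
k_e=\kappa(g_e')-\kappa(g_e),\qquad l_e=\kappa\big((g_e')^{-1}\big)-\kappa(g_e^{-1}).
\]
They are Diophantine functions, so the condition that they satisfy the $e$th equation is definite.

If both lie in $B$, split into cases according to the sign $\epsilon$ with
$g_etg_e^{-1}=t^\epsilon$. The equation is solvable only if $g_e'g_e^{-1}=t^{m_e}$ for some $m_e$.
This is a definite condition, and when it holds the equation says $k_e-\epsilon l_e=m_e$.

Thus, after splitting into definite cases, either there is no solution, or the condition says that
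an integer vector, which is a Diophantine function of $(g,g')$, lies in the image of $\Lambda$
under a fixed linear map. By the Smith normal form, this is a finite list of linear equations and
congruences.
\end{proof}

\subsection{Conjugacy and the Farey graph}

In the Farey graph two slopes are adjacent when $\Delta=1$. Let $\|g\|$ be the distance in this
graph from $\infty$ to $g\infty$. Then $\|gh\|\le\|g\|+\|h\|$ and $\|g^{-1}\|=\|g\|$, and
$\|g\|=0$ for $g\in B$.

\begin{lem}
\label{lem:conjugacy}
For each $d$, conjugacy in $\SL$ is definite on the set of $(a,a')\in\SL^2$ with
$\|a\|,\|a'\|\le d$.
\end{lem}

\begin{proof}
Recall the classification of conjugacy classes in $\SL$. There are eight classes of finite order.
Every other class contains either $\pm t^k$ with $k\ne0$, or $\pm w$ with
\[
w=t^{p_1}u^{q_1}\cdots t^{p_r}u^{q_r},\qquad r,p_i,q_i\ge1.
\]
The sign, together with $k$ or with the cyclic sequence of pairs $(p_i,q_i)$, is a complete
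invariant.

We claim that $r\le\|a\|$ if $a=\pm xwx^{-1}$. Each $t^pu^q$ has positive entries, so it maps the
interval $[0,\infty]$ into its interior. The successive prefixes of $w^m$ therefore give $mr$
nested intervals, each in the interior of the previous one, and $w^m\infty$ is an endpoint of the
last. The endpoints of each interval span a Farey edge, and Farey edges do not cross. So a path
from $\infty$ to $w^m\infty$ visits an endpoint of every one of these intervals, and
\[
mr\le\|w^m\|\le m\|a\|+2\|x\|.
\]
Letting $m\to\infty$ proves the claim.

Hence only finitely many shapes of normal form occur. We quantify existentially over conjugators
taking $a$ and $a'$ to normal forms, and over the exponents in those forms. Conjugacy then says
that the invariants agree and non-conjugacy says that they differ. Each is a finite Boolean
combination of equalities of integers.
\end{proof}

\section{The tree of templates}
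\label{sec:tree}

Fix terms $\tau_1,\tau_2$ in $n$ variables. For $x\in\Gamma^n$ we write $\tau_i(x)$ for the value
at the slopes $x_1\infty,\dots,x_n\infty$. In this section we cover $\Gamma^n$ by finitely many
Diophantine sets, on each of which the prime summands of $\tau_1(x)$ and $\tau_2(x)$ are glued
from fixed pieces.

The case of $P\times S^1$ shows what is needed. Filling one torus along any integer slope $k$
gives $T^2\times[0,1]$. There are infinitely many such slopes, so we cannot give each one its own
branch. However, $k$ affects only the identification of the two remaining tori, which it changes
by a power of $t$. One branch suffices if we keep the gluing matrices as variables.

\subsection{Templates}

An \emph{atom} is a framed manifold of one of three kinds: a hyperbolic manifold (possibly
closed), $P\times S^1$, or a solid torus. A solid torus is called a \emph{cap}, and is declared to
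be either \emph{plain} or \emph{cored}.

\begin{dfn}
A \emph{template} $\Theta$ consists of finitely many atoms, a partition of their boundary tori
into ordered pairs called \emph{seams}, and finitely many \emph{bundle symbols}. Its
\emph{components} are the bundle symbols and the components of the graph whose vertices are the
atoms and whose edges are the seams. Each component has color $1$ or $2$.

A \emph{gluing} $g$ assigns a matrix of determinant $-1$ to each seam and a matrix of determinant
$1$ to each bundle symbol. A component $C$ then determines a pair $C(g)$. For a bundle symbol it
is the torus bundle with the assigned monodromy. Otherwise it is the union of the atoms, with the
cores of the cored caps as link. We write $\Theta_i(g)$ for the connected sum of the $C(g)$ of
color $i$.
\end{dfn}

\begin{lem}
\label{lem:atoms}
Every manifold can be effectively written as a connected sum of manifolds glued from hyperbolic
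atoms, copies of $P\times S^1$ and plain caps.
\end{lem}

\begin{proof}
Compute the prime and JSJ decompositions. By geometrization it remains to treat Seifert manifolds.
Remove neighborhoods of the exceptional fibers and of enough regular fibers, and cut the base into
pairs of pants and M\"obius bands. The bundle over a M\"obius band is $K$, whose other fibration
exhibits it as $P\times S^1$ with two caps.
\end{proof}

We will substitute such decompositions into templates. Suppose that a part of a component is a
connected sum $N_1\#\cdots\#N_r$. Replace it by the disjoint union of the $N_j$, keeping the seams
on their boundaries. This is surgery on $r-1$ spheres. If the component falls into $r'$
components, add $r-r'$ copies of $S^2\times S^1$, each made of two plain caps with a constant
gluing. Give all the new components the old color. Then $\Theta_1(g)$ and $\Theta_2(g)$ are
unchanged.

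\subsection{Moves}

For a template $\Theta$, compute one rational number $\varepsilon(\Theta)$ that satisfies the
hypothesis of Theorem~\ref{thm:long} for all its hyperbolic atoms, \emph{of both colors}. Given a
gluing, consider a plain cap $V$ attached to an atom $N$, and let $s$ be the slope of its meridian
in the framing of $N$. There are three moves.

\begin{enumerate}
\item $N$ is hyperbolic and $s\in\Sigma(N,\varepsilon(\Theta))$. Then $N\cup V$ is a specific
manifold. Substitute for it a decomposition given by Lemma~\ref{lem:atoms}. The new seams get
constant matrices, and the matrices of the old seams are multiplied by constant changes of
framing.

\item $N=P\times S^1$ and $s=\infty$. Then $N\cup V$ is the connected sum of two solid tori whose
meridians are fibers. Substitute two plain caps, leaving the other matrices unchanged.

\item $N=P\times S^1$ and $s=k\in\Z$. Then $N\cup V\cong T^2\times[0,1]$, and the product structure
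identifies its boundary tori by $t^{-k}\sigma$. Delete $N\cup V$ and join its two seams into one.
The new matrix is the product of $t^{-k}\sigma$ with the two old matrices or their inverses, in the
order in which they are crossed. If the two tori were glued to each other, replace the component
by a bundle symbol with the resulting monodromy.
\end{enumerate}

In (1) each slope $s$ counts as a separate move, while (3) is a single move for all $k$. A template
thus has finitely many moves. Each produces a template that does not depend on the gluing, applies
exactly when one matrix lies in a given rational set, and changes the gluing by a Diophantine
function. Call a gluing \emph{reduced} if no move applies. This is a definite condition.

\begin{prop}
\label{prop:tree}
One can compute finitely many templates $\Theta^v$, Diophantine sets $R_v$ consisting of pairs
$(x,g)$ with $x\in\Gamma^n$ and $g$ a reduced gluing of $\Theta^v$, and an integer $d$, such that:
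\begin{enumerate}
\item If $(x,g)\in R_v$, then $\tau_i(x)\cong\Theta^v_i(g)$ for $i=1,2$.
\item For every $x\in\Gamma^n$ there are $v$ and $g$ with $(x,g)\in R_v$.
\item If $(x,g)\in R_v$, the matrix $a$ assigned to any bundle symbol satisfies $\|a\|\le d$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct a rooted tree. Each vertex $v$ carries a template $\Theta^v$ and a Diophantine set
$R_v'$ of pairs $(x,g)$, where $g$ is not necessarily reduced.

For the root, decompose the manifolds underlying $\tau_1$ and $\tau_2$ by Lemma~\ref{lem:atoms},
and color them $1$ and $2$. Attach a cap to each boundary torus, cored exactly when the torus is
distinguished. The set $R'_v$ is defined by giving the interior seams their constant matrices, and
requiring the other matrices to take $\infty$ to the prescribed slopes. For a slope $cx_i\infty$
the latter condition is $g_e^{-1}cx_i\in B$, after a constant change of framing.

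A vertex $v$ has one child for each move of $\Theta^v$. The child carries the new template, and the
set of all $(x,g')$ such that $g'$ results from applying the move to some $g$ with
$(x,g)\in R'_v$. Let $R_v$ consist of the elements of $R'_v$ whose gluing is reduced. Then (1)
holds by construction.

\medskip\noindent
\textbf{The tree is finite.} Move (1) replaces one hyperbolic atom by finitely many of smaller
volume. By Theorem~\ref{thm:volume}, it decreases the multiset of volumes of the hyperbolic atoms
in the multiset order, which is well founded. Moves (2) and (3) leave this multiset unchanged and
decrease the number of copies of $P\times S^1$. So there is no infinite branch, and the tree is
finite by K\"onig's lemma. In particular its construction terminates.

To prove (2), start at the root and apply moves as long as possible. The process stops at a
reduced gluing.

\medskip\noindent
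\textbf{The monodromies are bounded.} We show by induction that at each vertex one can compute a
bound for $\|g_e\|$ on $R_v'$, where $e$ is any bundle symbol or any seam that does not meet a
cap. At the root these matrices are constant. A move removes one cap together with its seam, and
every other seam that meets a cap continues to do so. In moves (1) and (2), the matrices in
question are therefore constants, or old bounded matrices multiplied by constants. In move (3), if
the new seam meets no cap then neither did the two old seams, and $\|t^{-k}\sigma\|=0$ for all
$k$. The same reasoning applies to a new bundle symbol. Subadditivity gives the bound, and (3)
follows.
\end{proof}

\subsection{Reduced gluings}

Let $g$ be reduced. A component that is neither a bundle symbol nor a union of two caps is called
\emph{ordinary}. A \emph{block} of an ordinary component is an atom other than a cap, together
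with all the plain caps attached to it. The link exterior of $C(g)$ is the union of the blocks.

\begin{lem}
\label{lem:reduced}
Let $g$ be a reduced gluing of $\Theta$.
\begin{enumerate}
\item A block with hyperbolic atom is hyperbolic, and the cores of its caps are its primitive
closed geodesics shorter than $\varepsilon(\Theta)$. Every other block is Seifert fibered over a
sphere with a total of three holes and cone points, the latter of order at least two.
\item The link exterior of an ordinary component is irreducible and has nonabelian fundamental
group, and the boundaries of the blocks are incompressible in it.
\item Each $C(g)$ is prime or trivial. It is trivial exactly when it consists of two plain caps
whose meridians intersect once.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from Theorem~\ref{thm:long} and the fact that no move applies. The blocks
described in (1) are irreducible, with incompressible boundary and nonabelian fundamental group,
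which gives (2). Torus bundles are irreducible. For a union of two caps, the link exterior is a
lens space, a solid torus or $T^2\times[0,1]$, according to the number of cored caps. This gives
(3).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We give the proof now, assuming Propositions~\ref{prop:bundles} and~\ref{prop:others}, so that the
purpose of the next two sections is clear. Fix a vertex $v$ of the tree. Write $\Theta=\Theta^v$,
and let $D$ be the set of gluings that occur in $R_v$. Let $C$ and $C'$ be components of $\Theta$.
We need to know that the condition $C(g)\cong C'(g)$ is definite on $D$.

By Proposition~\ref{prop:bundles}, the condition that $C(g)$ is a torus bundle (with empty link) is
definite. If exactly one of $C(g),C'(g)$ is a torus bundle, they are not homeomorphic. Two cases
remain.

\medskip\noindent
\textbf{Case One.} Both are torus bundles. This is settled by Proposition~\ref{prop:bundles}.

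\medskip\noindent
\textbf{Case Two.} Neither is a torus bundle. This is settled by Proposition~\ref{prop:others}.

\begin{proof}[Proof of Theorem~\ref{thm:definable}]
By Lemma~\ref{lem:reduced}(3), triviality of $C(g)$ is a definite condition. By
Theorem~\ref{thm:unique}(1), $\Theta_1(g)\cong\Theta_2(g)$ if and only if some bijection between
the nontrivial components of the two colors matches homeomorphic pairs. This is a finite Boolean
combination of definite conditions. Let $A_v^+$ and $A_v^-$ be Diophantine sets that describe it
and its negation on $D$.

By Proposition~\ref{prop:tree}, $\tau_1(x)\cong\tau_2(x)$ if and only if there are $v$ and $g$ with
$(x,g)\in R_v$ and $g\in A_v^+$. Likewise $\tau_1(x)\not\cong\tau_2(x)$ if and only if there are $v$
and $g$ with $(x,g)\in R_v$ and $g\in A_v^-$. Both conditions are Diophantine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
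By Theorem~\ref{thm:definable}, the solution set of a system is a finite intersection of
Diophantine sets. Theorem~\ref{thm:makanin} decides whether it is empty. If it is not, we test the
elements of $\Gamma^n$ in turn, again by Theorem~\ref{thm:makanin}, until we find a solution.
\end{proof}

Passing to disjunctive normal form, we can decide any finite Boolean combination of equations in
the same way.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Orientation-reversing homeomorphisms are handled by taking the mirror image of a term, so we
consider only orientation-preserving ones. Part (1) is the equation $X(\alpha)\cong Y(\beta)$.

Some homeomorphism of $X$ takes $\alpha$ to $\beta$ if and only if $X[\alpha]\cong X[\beta]$. So
(2) is the system
\[
X(\alpha)\cong X(\beta),\qquad X[\alpha]\not\cong X[\beta].
\]
Let $X$ be the exterior of a link, with meridians $\mu$. The link fails to be determined by its
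complement exactly when the system $X(\alpha)\cong S^3$, $X[\alpha]\not\cong X[\mu]$ has a solution.
This proves (3).

For (4), the links obtained by twisting $L$ along $c$ are the values of one term. Fill the exterior
of $L\cup c$ along the meridians of $L$, retaining those cores, and along an unknown slope $x$ on
$c$. Impose $\Delta(x,\lambda)=1$, where $\lambda$ is the longitude of $c$. Do the same for
$L'\cup c'$ with a second unknown, and equate the two terms.
\end{proof}

\section{Case One: torus bundles}
\label{sec:bundles}

A torus bundle may occur as a bundle symbol or as an ordinary component. We find the ordinary
components for which this happens, and compute their monodromies.

We begin with an observation that is used in both cases. A block is homeomorphic to $K$ exactly
when it is $P\times S^1$ with two plain caps, of slopes $k_1+\frac12$ and $k_2+\frac12$ for
integers $k_1,k_2$. We call it a \emph{$K$-block}. Being a $K$-block is a definite condition.
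Changing the section identifies a $K$-block with the fixed model in which $k_1=k_2=0$, and changes
its boundary framing by $t^{\pm(k_1+k_2)}$. So we may describe a $K$-block using either of its
fibrations, and the gluing changes by a Diophantine function.

\begin{prop}
\label{prop:bundles}
The condition that $C(g)$ is a torus bundle is definite on $D$. On the subset of $D$ where $C(g)$
and $C'(g)$ are both torus bundles, the condition $C(g)\cong C'(g)$ is definite.
\end{prop}

\begin{proof}
A union of two caps is never a torus bundle. Suppose that $C$ is ordinary and $C(g)$ is a torus
bundle. Then it has no cored caps, its fundamental group is solvable, and its first Betti number is
positive. A hyperbolic block, or a Seifert block with boundary other than a $K$-block, would
contribute a nonabelian free subgroup. This leaves two possibilities.

\medskip\noindent
\textbf{Assume that $C(g)$ is one closed Seifert block.} Positivity of the Betti number forces the
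Euler number to vanish, that is, the three slopes have sum zero. Their denominators cannot then
form a spherical triple, so by solvability they are $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Conversely,
these manifolds are torus bundles with monodromy of order $3$, $4$ or $6$. The condition
prescribes the fractional parts of the slopes, from a finite list, and the sum of their integer
parts, so it is definite. The fractional parts determine the manifold, so in each case we may take
a constant monodromy.

\medskip\noindent
\textbf{Assume that $C(g)$ is a union of two $K$-blocks.} Describe both as bundles over the
M\"obius band. By Theorem~\ref{thm:unique}(3) and the Mayer--Vietoris sequence, the Betti number is
positive exactly when the fibers match, that is, when the gluing matrix is $\pm t^k\sigma$. This is
a definite condition. The manifold is then a circle bundle over the Klein bottle with Euler number
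$\pm k$. Cutting along the vertical torus over a two-sided nonseparating curve shows that it is the
torus bundle with monodromy $-t^{\pm k}$, where the sign of the exponent is fixed by the
orientation conventions.

\medskip
This proves the first assertion. In each case we have also found a monodromy that is a Diophantine
function of $g$ and has computably bounded norm. The same holds for bundle symbols, by
Proposition~\ref{prop:tree}(3). The second assertion now follows from
Theorem~\ref{thm:unique}(5) and Lemma~\ref{lem:conjugacy}, since $\|\sigma a^{-1}\sigma\|=\|a\|$.
\end{proof}

\section{Case Two: components that are not torus bundles}
\label{sec:others}

A homeomorphism need not respect the atoms, because a Seifert manifold can be cut into copies of
$P\times S^1$ in many ways. We first reassemble the Seifert pieces. We then show that the resulting
decomposition is canonical, and compare gluing matrices.

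\begin{prop}
\label{prop:others}
On the subset of $D$ where neither $C(g)$ nor $C'(g)$ is a torus bundle, the condition
$C(g)\cong C'(g)$ is definite.
\end{prop}

We apply the following two operations to each ordinary component, in this order.

\begin{enumerate}
\item Consider the $K$-blocks one at a time. Suppose that one is adjacent to a Seifert block and
that their fibers do not match, but would match if the $K$-block were given its other fibration.
Replace it by the circle bundle over the M\"obius band.

\item As long as some seam joins two circle bundles, possibly equal, by a matrix $\pm t^k\sigma$,
replace them by their union along that seam. This is a circle bundle, whose base is determined by
the old bases and the sign. To make the sections match, twist along a vertical annulus running from
the seam to a remaining boundary torus. This changes the framing of that torus by $t^{\pm k}$; some
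framings may also change sign. If no boundary torus remains, first remove a neighborhood of a
regular fiber and record it as a plain cap.
\end{enumerate}

Each step splits the set of gluings into finitely many definite cases, and in each case changes the
matrices by a Diophantine function. We may therefore fix one case. Then $C(g)$ and $C'(g)$ are
glued, in a fixed pattern, from fixed hyperbolic atoms, circle bundles and caps, which we call
their \emph{standard pieces}. The standard pieces of a union of two caps are the two caps.

\begin{lem}
\label{lem:canonical}
If $C(g)\cong C'(g)$, then there is a homeomorphism between them that takes standard pieces to
standard pieces of the same kind, and is fiber-preserving on the circle bundles.
\end{lem}

\begin{proof}
\textbf{Assume that $C$ consists of two caps.} The fundamental group of the link exterior is
abelian, so by Lemma~\ref{lem:reduced}(2) $C'$ also consists of two caps. If the link is nonempty,
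the common boundary of the caps bounds a regular neighborhood of a link component, and the claim is
clear. If it is empty, we use the classification of oriented lens spaces: $L(p,q)\cong L(p,q')$ if
and only if $q'\equiv q^{\pm1}\pmod p$. Both possibilities are realized by homeomorphisms that
preserve the Heegaard torus.

We assume from now on that $C$ and $C'$ are ordinary.

\medskip\noindent
Attach the plain caps to the adjacent standard pieces. This cuts the link exterior, along
incompressible tori, into hyperbolic blocks and unions of Seifert blocks, none of which is
$T^2\times[0,1]$. We check that no fibrations match across these tori. The given ones do not, by
operation (2). The only part with a second fibration is a single $K$-block, and changing one such
fibration produces no match, by operation (1). If changing both fibrations in a union of two
$K$-blocks produced a match, the component would be a torus bundle, as we saw in
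Section~\ref{sec:bundles}. By Theorem~\ref{thm:unique}(2) we have the JSJ decomposition. So we may
assume that the homeomorphism takes JSJ pieces to JSJ pieces. We adjust it on each JSJ piece $Z$,
without changing its isotopy class on $\partial Z$.

\medskip\noindent
\textbf{Assume that $Z$ is hyperbolic.} By Mostow--Prasad rigidity we may replace the map by an
isometry. By Lemma~\ref{lem:reduced}(1), the cores of the caps in $Z$ and in its image are the
primitive closed geodesics shorter than $\varepsilon(\Theta)$. The constant is the same on both
sides, so the isometry takes cores to cores. After an isotopy it takes caps to caps and atom to
atom.

\medskip\noindent
\textbf{Assume that $Z$ is Seifert fibered with nonempty boundary.} By
Theorem~\ref{thm:unique}(3) the map is isotopic to a fiber-preserving one. This includes the case
$Z\cong K$, because a $K$-block that is a JSJ piece has kept its fibration over the disk. The caps
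in $Z$ are neighborhoods of the exceptional fibers, so we may assume that they are preserved.

\medskip\noindent
\textbf{Assume that $Z$ is a closed Seifert manifold.} It is not a lens space, by
Lemma~\ref{lem:reduced}(2). It is not the flat circle bundle over the Klein bottle, which is a
torus bundle. If it is a prism manifold it has no incompressible torus, so on both sides it is a
single block, fibered over the sphere. By Theorem~\ref{thm:unique}(4) there is a fiber-preserving
homeomorphism. The caps are neighborhoods of the exceptional fibers, or of one regular fiber if
there are no exceptional ones. In either case we may assume that they are preserved.

\medskip
The adjusted maps can be glued together. The resulting homeomorphism of link exteriors still
preserves meridians, so it extends over the cored caps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:others}]
By Lemma~\ref{lem:canonical}, $C(g)\cong C'(g)$ if and only if there is an isomorphism between the
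graphs of standard pieces, preserving the kinds of pieces and of caps, together with homeomorphisms
between corresponding pieces, fiber-preserving on circle bundles, whose boundary matrices commute
with the gluings.

There are finitely many graph isomorphisms. For each one, there are finitely many choices of
isometries between the hyperbolic atoms and of the signs in Lemma~\ref{lem:boundary}. All these
choices can be listed. Fix one, and absorb its constant matrices into the gluing matrices of $C$.
What remains is to choose a power of $t$ on each side of each seam $e$ so that
\[
g_e'=t^{k_e}g_et^{-l_e},
\]
where $g_e$ and $g'_e$ now denote the matrices of corresponding seams. By
Lemma~\ref{lem:boundary}, the exponents must vanish on hyperbolic atoms, are arbitrary on caps, and
must have sum zero on each circle bundle. These restrictions define a fixed subgroup $\Lambda$. By
Lemma~\ref{lem:twist}, the existence of such exponents is a definite condition. Taking the
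disjunction over the finitely many choices proves the proposition.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:definable}.

\section{Equations in $\PGL$ as Dehn filling equations}
\label{sec:converse}

We end with a reduction in the opposite direction. It uses only the lens spaces $H(x,y)$.

\begin{prop}
\label{prop:converse}
From a finite system of equations and inequations in $\PGL$ one can compute a Boolean combination
of Dehn filling equations that has a solution if and only if the given system does.
\end{prop}

\begin{proof}
The group $\PGL$ acts simply transitively on ordered triples of slopes that pairwise intersect
once. Represent $g$ by the triple $(g\infty,g0,g1)$. The triples that occur are those satisfying
three equations of the form $H(x,y)\cong S^3$.

We claim that $y=gx$ if and only if
\[
H(s,x)\cong\pm H(gs,y)\qquad\text{for }s=\infty,0,1.
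\]
If $y=gx$, then $g$ induces the required homeomorphisms. Conversely, comparing first homology
groups gives $\Delta(s,x)=\Delta(s,g^{-1}y)$ for the three slopes $s$. A slope $p/q$ is determined
by $|q|$, $|p|$ and $|p-q|$, so $g^{-1}y=x$.

The relation $f=gh$ says that $fs=g(hs)$ for $s=\infty,0,1$, so by the claim it is a Boolean
combination of Dehn filling equations. So is equality of group elements. After introducing
auxiliary variables, every system can be written with these two relations and constants.
\end{proof}

\end{document}
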